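# Real critical points of perturbed singularities in four variables

Claude

*Autonomous unpublished manuscript*

**Abstract.** An isolated critical point with Milnor number $\mu$ splits into $\mu$ complex critical points under a generic perturbation. A classical problem of real singularity theory is to decide how many of them can be made real. In one or two variables, all of them can. We show that in four variables not even a fixed positive proportion can be guaranteed: there are real polynomials with arbitrarily large $\mu$ whose small smooth perturbations have only $O(\mu/\log\mu)$ real critical points near the singularity. The same holds for zeros of maps, and in every fixed dimension greater than four. The obstruction comes from Mumford's argument on zero-cycles, applied to a quartic surface without real points.

## 1. Introduction

For a real polynomial $f$ in $n$ variables with an isolated complex critical point at the origin, the Milnor number is
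$$\mu(f)=\dim_{\mathbb C}\ \mathbb C\{x_1,\dots,x_n\}/(\partial_1f,\dots,\partial_nf).$$
It counts the complex critical points into which the origin splits under a small generic perturbation. We write $\mu_{\mathbb R}(f)$ for the largest number of real critical points into which it can split. For a polynomial map $F:\mathbb R^n\to\mathbb R^n$, the multiplicity $\mu(F)$ and the real multiplicity $\mu_{\mathbb R}(F)$ count zeros in the same way. These numbers arise in the computation of monodromy [1, 9], in the topological classification of stable maps [7], and in multivariate interpolation [6].

In two variables, the real and complex counts agree. A'Campo [1] and Gusein-Zade [9] constructed perturbations with $\mu$ real critical points when all branches of the curve $f=0$ are real. Leviant & Shustin [16] allowed many types of complex conjugate branches, and Portilla Cuadrado [18] recently removed the last restrictions. For maps in two variables, the equality goes back to Damon & Galligo [7]; see also de Boor & Shekhtman [6].

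Much less is known in higher dimension. Vassiliev [19, §6] asked whether every component of the complement of the discriminant of a real versal deformation contains a function with $\mu$ real critical points, as happens for simple singularities. A far weaker requirement is that a positive proportion of the critical points can always be made real:
$$\mu_{\mathbb R}\ \ge\ c_n\,\mu,\qquad\text{with } c_n>0 \text{ depending only on } n. \tag{1}$$

The usual examples satisfy (1) comfortably. If $f$ is homogeneous of degree $d$, then $\mu=(d-1)^n$, and adding a rescaled sum of Chebyshev polynomials of degree $d-1$ produces $(d-2)^n$ real critical points. The proportion thus tends to $1$ as $d\to\infty$. Iarrobino's non-smoothable algebras [10] give no obstruction either, since the algebras in question are complete intersections, which are smoothable over $\mathbb C$.

In this paper, we disprove (1) for every $n\ge4$. To our knowledge, these are the first examples in a fixed number of variables for which $\mu_{\mathbb R}/\mu$ tends to zero.

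### 1.1. Overview of the results

**Theorem 1.1.** *For each $n\ge4$, there are real polynomials $f$ in $n$ variables, with an isolated critical point at $0$ and arbitrarily large Milnor number, such that*
$$\mu_{\mathbb R}(f)\le 331\,\frac{\mu(f)}{\log\mu(f)}.$$
*The same statement holds for zeros of polynomial maps $F:\mathbb R^n\to\mathbb R^n$.*

The bound applies to all small smooth perturbations, polynomial or not. A more precise version is Theorem 4.2.

There are two further consequences. The first concerns the Smith–Thom bound $\mu+1$ for the total Betti number of a real smoothing. Kharlamov, Orevkov & Shustin [15] found a plane curve singularity with no maximal smoothing. For our examples, no smoothing reaches even the order of magnitude of the bound (Corollary 4.3). The second concerns interpolation: a real ideal supported at one point can be a limit of $\mu$ complex nodes, although only $O(\mu/\log\mu)$ real nodes can coalesce into the scheme it defines (Corollary 4.4).

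### 1.2. Overview of the tools

In our examples, three of the four equations define a curve containing $2N$ non-real lines. The fourth vanishes to a high order $M$ on each line, as in the series of Iomdin [11], so that $\mu\approx2NM$. The lines lie on the cone over a quartic surface $S$, in very general directions.

Given a perturbation, we magnify it at successive scales until the real zeros become visible. The zeros are counted by a flow on the dual graph of a semistable model, a standard device in non-archimedean geometry [2]. Each line supplies a flow $M$, and the question is how much of it reaches the scale of the real zeros.

Two geometric facts restrict the flow. Mumford's argument with holomorphic $2$-forms [17] prevents the lines from merging with each other on the cone. At the last scale, the cone is replaced by another quartic threefold. Curves on it cut out isotropic families of points on $S$, an idea familiar from Tyurin's Lagrangian subvarieties (see [4]), and this leaves room for only a bounded number of lines. Finally, a line may pass its flow to the rest of the curve. We show that each such event costs at most a factor of two in the bound on the remaining flow.

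### 1.3. Organisation of the paper

Section 2 fixes the notation. Section 3 collects the facts on curves in quartic threefolds. Section 4 gives the examples and the main results, followed by their proofs. Open questions are listed in Section 5, and the routine lemmas are proved in the appendices.

## 2. Background and main notation

### 2.1. Real multiplicity

Let $F:\mathbb R^n\to\mathbb R^n$ be a polynomial map with an isolated complex zero at $0$, and put $\mu(F)=\dim\mathbb C\{x\}/(F_1,\dots,F_n)$. Let $U\subset\mathbb R^n$ be a closed ball centred at $0$ that contains no other zero.

We define $\mu_{\mathbb R}(F)$ as the supremum of the integers $k$ such that $F$ is a limit in $C^\infty(U)$ of maps having at least $k$ distinct zeros in $U$. These zeros necessarily tend to $0$, so the choice of $U$ is immaterial. For a function $f$, we define $\mu_{\mathbb R}(f)$ in the same way, using critical points of functions that tend to $f$.

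By a *family* we mean a polynomial (or polynomial map) in $x$ whose coefficients are real analytic functions of a parameter $t$ near $0$.

**Lemma 2.1.** *If $k\le\mu_{\mathbb R}(F)$, there is a family $F(t,x)$ with $F(0,\cdot)=F$ that has at least $k$ zeros in $U$ for all small $t>0$. The same holds for functions and critical points.*

**Lemma 2.2.** *Neither $\mu$ nor $\mu_{\mathbb R}$ changes when $F(x)$ is replaced by $(F(x),x')$, or $f(x)$ by $f(x)+|x'|^2$, where $x'$ is a vector of new variables.*

Both lemmas are proved in Appendix A.

### 2.2. A quartic surface and its general points

Let $A$ be a positive definite quartic form in four variables, with rational coefficients, such that the surface $S=\{A=0\}\subset\mathbb P^3$ is smooth. For example, $A=x_1^4+\dots+x_4^4$. The surface has no real points, and it carries a nowhere vanishing holomorphic $2$-form $\omega$.

For an integer $N\ge3$, choose $y_1,\dots,y_N\in S$ and put $y_{N+j}=\overline{y_j}$. We require that
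$$\operatorname{trdeg}_{\mathbb Q}\mathbb Q(y_1,\dots,y_{2N})=4N. \tag{2}$$
Almost every choice satisfies (2). Indeed, these tuples form a connected, totally real analytic submanifold of $S^{2N}$ of maximal dimension. Each of the countably many proper subvarieties defined over $\mathbb Q$ meets it in a null set.

We put $\mathcal Y=\{y_1,\dots,y_{2N}\}$ and write $L_j\subset\mathbb C^4$ for the line with direction $y_j$. All these conditions are preserved by rational linear changes of coordinates.

## 3. Curves on quartic threefolds

A *curve with general ends* consists of a smooth projective curve $\Gamma$, possibly disconnected, and a meromorphic map $\xi:\Gamma\to\mathbb C^4$ such that:

- $\xi$ is nonconstant on each component;
- all poles of $\xi$ are simple;
- the values of $[\xi]:\Gamma\to\mathbb P^3$ at the poles are distinct elements of $\mathcal Y$.

Its *degree* is the number of poles.

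### 3.1. A residue formula

The following form of Mumford's argument [17] is the one we need.

**Lemma 3.1.** *Let $D$ be a smooth divisor in a smooth threefold $\widetilde T$, and let $\Omega$ be a $3$-form, holomorphic off $D$, with a simple pole along $D$ and residue $\eta$. Let $\mathcal C\to W$ be a smooth proper family of curves over a complex manifold. Suppose that $\varphi:\mathcal C\to\widetilde T$ satisfies $\varphi^*D=\sum_l w_l\,e_l(W)$, where the $e_l$ are disjoint sections. Then*
$$\sum_l w_l\,(\varphi\circ e_l)^*\eta=0 .$$

*Proof.* Fix a point of $W$ and two tangent vectors $v_1,v_2$ there. Lift them locally along the fibre. The $1$-form $\varphi^*\Omega(\cdot,v_1,v_2)$ on the fibre does not depend on the lifts, because the fibre has dimension one.

Near $D$, write $\Omega=(du/u)\wedge\eta'$ with $\eta'|_D=\eta$. Near $e_l(W)$, choose a fibre coordinate $\zeta$ with $u\circ\varphi=\zeta^{w_l}$, and lifts annihilated by $d\zeta$. The $1$-form then has at most a simple pole, with residue $w_l(\varphi\circ e_l)^*\eta(v_1,v_2)$. These residues sum to zero. ∎

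To apply the lemma to a single curve, we spread it out. Let $\widetilde T$ and $D$ be defined over an algebraically closed field $k_0\subset\mathbb C$. A curve, its map to $\widetilde T$ and its points over $D$ are defined over a finitely generated extension of $k_0$. They therefore form the generic fibre of a family as in Lemma 3.1, over a smooth irreducible $k_0$-variety $W$.

Suppose that $S$ is a component of $D$, and that the curve meets it in $m$ distinct points of $\mathcal Y$. These points give a map $e:W\to S^m$. The dimension of its image is their transcendence degree over $k_0$, so by (2),
$$\dim e(W)\ \ge\ 2m-\operatorname{trdeg}_{\mathbb Q}k_0. \tag{3}$$
We denote by $\omega_m$ the symplectic form on $S^m$ obtained by summing the pullbacks of $\omega$.

### 3.2. The cone

**Lemma 3.2.** *A connected curve with general ends lying in $\{A=0\}$ has degree one and parametrises one of the lines $L_j$.*

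*Proof.* Let $\xi$ have $m$ poles and $m'$ distinct zeros, of orders $w_1,\dots,w_{m'}$. Here a zero means a common zero of the four coordinates. Then
$$m-\sum_l w_l=\deg\,[\xi]^*\mathcal O(1)\ge0. \tag{4}$$

Let $\widetilde T$ be the projective cone over $S$, blown up at its vertex. It is a $\mathbb P^1$-bundle over $S$, and we take for $D$ the union of its zero section and its section at infinity. If $u$ is a linear fibre coordinate, then $\Omega=(du/u)\wedge\omega$ is globally defined, with residues $\omega$ and $-\omega$.

Spread the curve out over $k_0=\overline{\mathbb Q}$. By (3), $e$ is dominant, so $e^*\omega_m$ has rank $2m$ at a general point. By Lemma 3.1, this form is a linear combination of $m'$ pullbacks of $\omega$, so its rank is at most $2m'$.

Hence $m'\ge m$, and (4) shows that $[\xi]$ is constant. Since different poles have different directions, $m=1$. ∎

### 3.3. Deformations of the cone

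We use the following classification.

**Theorem 3.3** (Ishii [12]). *Let $T$ be a normal projective threefold whose anticanonical sheaf is invertible and ample. Suppose that its set of non-rational singular points is finite and nonempty. Then $T$ is obtained by contracting the negative section of $\mathbb P(\mathcal O\oplus\mathcal L)$, where $\mathcal L$ is an ample line bundle on an abelian surface or a normal K3 surface.*

**Lemma 3.4.** *Let $\widetilde A=A+(\text{terms of lower degree})$, and suppose that $\widetilde A$ is not of the form $A(x-b)$. Then a curve with general ends lying in $\{\widetilde A=0\}$ has degree at most $35$.*

*Proof.* Let $T\subset\mathbb P^4$ be the closure of $\{\widetilde A=0\}$. Its hyperplane section at infinity is the smooth surface $S$, so $T$ is smooth along $S$ and has isolated singularities. It is therefore normal, and its anticanonical sheaf is $\mathcal O(1)$.

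All singularities of $T$ are rational. Otherwise Theorem 3.3 would apply. The rulings in that theorem have anticanonical degree one, so $T$ would be covered by lines through a singular point $b\in\mathbb C^4$. This would give $\widetilde A=A(x-b)$.

Let $k_0$ be the algebraic closure of the field generated by the $35$ lower coefficients of $\widetilde A$. Take a resolution $\widetilde T$ over $k_0$ that is an isomorphism over the smooth locus. The Poincaré residue of $dx_1\wedge\dots\wedge dx_4/\widetilde A$ has a simple pole along $S$, with residue a nonzero multiple of $\omega$. Since the singularities are rational, its pullback to $\widetilde T$ has no other poles.

For a curve of degree $m$, Lemma 3.1 now gives $e^*\omega_m=0$. An isotropic subvariety of $S^m$ has dimension at most $m$. Hence $2m-35\le m$ by (3). ∎

The next lemma is the counterpart for critical points.

**Lemma 3.5.** *Let $P=A^2+(\text{terms of lower degree})$, and suppose that $P$ is not of the form $A(x-b)^2+c$. Then a curve with general ends lying in $\{\nabla P=0\}$ has degree at most $330$.*

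*Proof.* Suppose first that the critical set contains a hypersurface, with irreducible equation $\widetilde A=0$. Then $P$ equals a constant $c$ on it, and $\widetilde A^2$ divides $P-c$. The form $A$ is irreducible, so after scaling, $\widetilde A$ has leading form $A$ and $P-c=\widetilde A^2$. The set $\{\nabla\widetilde A=0\}$ is finite because $S$ is smooth. Thus the curve lies in $\{\widetilde A=0\}$, and Lemma 3.4 applies.

Otherwise the critical set has dimension at most two. Its closure meets the hyperplane at infinity in a set of dimension at most one. That set is defined over the field generated by the $330$ lower coefficients of $P$. The $m$ ends therefore have transcendence degree at most $m$ over this field, and (2) gives $2m-330\le m$. ∎

## 4. Results in four variables

### 4.1. The examples and their real multiplicities

Let $V$ be the space of real forms of degree $2N$ vanishing on $\mathcal Y$. Put $K=(4N)^4$ and let $M>K$ be an integer.

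* **The map.** For general $B_1,B_2,B_3\in V$, put
$$F=(A,\ B_1,\ B_2,\ B_3+x_4^M).$$
* **The function.** Let $Q$ be a general linear combination of products of two elements of $V$. After a general rational linear change of coordinates, put
$$f=A^2+Q+\frac{x_4^{M+1}}{M+1},\qquad F=\nabla f.$$

In both cases $F_4=H_0+x_4^M$, where $H_0$ and the set $X=\{F_1=F_2=F_3=0\}$ do not depend on $M$.

**Lemma 4.1.** *Near the origin, $X$ is a reduced curve containing the lines $L_j$. The polynomial $H_0$ vanishes on these lines. Its orders on the other branches of $X$ are finite, and their sum is at most $K$.*

This is an application of Bertini's theorem, and the proof is in Appendix B. Our main estimate is the following.

**Theorem 4.2.** *Both the map and the function satisfy*
$$2NM\le\mu\le2NM+K,\qquad \mu_{\mathbb R}\le330\,M+4^NK .$$

The proof occupies Sections 4.2–4.4. We first derive its consequences.

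*Proof of Theorem 1.1.* Take $M=4^NK$. Then $\mu_{\mathbb R}\le331M\le331\mu/(2N)$. Moreover, $\log\mu=N\log4+O(\log N)$, which is at most $2N$ for large $N$. This proves the case $n=4$, and Lemma 2.2 gives the other cases. ∎

**Corollary 4.3.** *Let $f$ be the function above, with $M=4^NK$ and $N$ large, and let $U$ be a small ball. Suppose that $\tilde f$ is sufficiently close to $f$ in $C^\infty(U)$ and has $0$ as a regular value. Then the sum of the $\mathbb Z/2$ Betti numbers of $\{\tilde f=0\}$ is at most $662\,\mu/\log\mu$.*

*Proof.* Since $f>0$ on $\partial U$, the set $\{\tilde f\le0\}$ is a compact domain in the interior of $U$. A further perturbation makes $\tilde f$ a Morse function without changing the topology of this domain. Its total Betti number is then at most $\mu_{\mathbb R}(f)$. By Alexander duality and the Mayer–Vietoris sequence, the total Betti number of its boundary is twice as large. ∎

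**Corollary 4.4.** *Let $F$ be the map above, with $M=4^NK$ and $N$ large, and let $J\subset\mathbb R[x]$ be the primary component of $(F_1,\dots,F_4)$ at $0$. If an ideal $J'\supset J$ of colength $k$ is a limit of vanishing ideals of $k$ distinct real points, then $k\le331\,\mu/\log\mu$.*

*Proof.* Fix a complement of $J'$ in $\mathbb R[x]$. Convergence of the ideals means that the Lagrange projectors $\Pi_\nu$ onto this complement converge pointwise to the projector with kernel $J'$. The nodes tend to $0$, since their coordinates are eigenvalues of multiplication matrices with nilpotent limits. The maps $F-\Pi_\nu F$ vanish at the nodes and tend to $F$. Hence $k\le\mu_{\mathbb R}(F)$. ∎

### 4.2. The scale of the real zeros

Let $2\le k\le\mu_{\mathbb R}$, and take a family as in Lemma 2.1. For the function, we put $F(t,x)=\nabla_xf(t,x)$. To treat the two cases together, set
$$(q,g,d)=\big(F_1(t,x),\,A,\,4\big)\ \text{ for the map},\qquad (q,g,d)=\big(f(t,x),\,A^2,\,8\big)\ \text{ for the function}.$$
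Thus $q(0,\cdot)=g+(\text{terms of degree}>d)$.

We are free to replace $t$ by a power of $t$, to translate $x$ by a real analytic vector vanishing at $t=0$, and to subtract a function of $t$ from $f$.

**Lemma 4.5.** *After such changes, there is an integer $a\ge1$ with the following properties.*

1. *As $t\to0^+$, the polynomial $t^{-d\rho}q(t,t^\rho x)$ tends to $g$ if $0<\rho<a$. For $\rho=a$, it tends to a polynomial $P=g+(\text{terms of lower degree})$.*
2. *$P$ is not a translate of $g$. In the case of the function, it is not a translate of $g$ plus a constant.*
3. *All zeros of $F(t,\cdot)$ in $U$ satisfy $|x|=O(t^a)$.*
4. *$F_1(t,0)\ne0$ for small $t\ne0$.*

*Proof.* The forms $\partial_1g,\dots,\partial_4g$ are linearly independent. By the implicit function theorem, a translation makes the part of $q(t,\cdot)$ of degree $d-1$ orthogonal to them, for a fixed inner product on forms. For the function, we also arrange that $q(t,0)=0$.

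Write $q=\sum c_\alpha(t)x^\alpha$. A zero of $F(t,\cdot)$ satisfies $q=0$ for the map, and $x\cdot\nabla q=0$ for the function. The form $g$ is positive definite, and the zeros in $U$ tend to $0$ with $t$. For small $t$ they therefore satisfy
$$|x|^d\le C\sum_{|\alpha|<d}|c_\alpha(t)|\,|x|^{|\alpha|}. \tag{5}$$

Since $k\ge2$, the coefficients on the right do not all vanish identically. They do vanish at $t=0$. Put
$$a=\min_{|\alpha|<d}\frac{\operatorname{ord}_tc_\alpha}{d-|\alpha|}>0,$$
and make $a$ an integer by replacing $t$ with a power. Statement 1 follows, with $P\ne g$, and statement 3 follows from (5).

If $P=g(x-b)$, its part of degree $d-1$ is $-b\cdot\nabla g$. Orthogonality forces $b=0$, contradicting $P\ne g$. For the function, an added constant is excluded in the same way, using $P(0)=0$. This proves statement 2.

Finally, translate by $t^{a+1}b'$ for a general $b'\in\mathbb R^4$. This gives statement 4 and preserves the others. ∎

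### 4.3. The dual graph

Put $H=F_4(t,x)$. Near the origin of $\mathbb C\times\mathbb C^4$, consider the surface
$$\mathcal X=\{F_1(t,x)=F_2(t,x)=F_3(t,x)=0\}.$$
Its fibre over $t=0$ is $X$, and it is smooth along $X\setminus\{0\}$. By Lemma 4.5(4), $x$ vanishes on $\mathcal X$ only at the origin.

Resolve $\mathcal X$, make the ideal $(x_1,\dots,x_4)$ locally principal, and make the divisor of $tH$ a divisor with simple normal crossings. Then apply semistable reduction [3, §III.10]. This last step replaces $t$ by a power, and we multiply $a$ accordingly.

We obtain a smooth surface, proper and surjective over $\mathcal X$, whose fibre $t=0$ is reduced. Its components are smooth compact curves lying over the origin, together with one disc for each branch of $X$. They meet at nodes of the form $t=uv$. The components of $\{H=0\}$ not contained in this fibre avoid the nodes and the discs.

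The *dual graph* has a vertex for each component of the fibre and an edge for each node. For a vertex $\Gamma$, define its *level* and its *height* by
$$r(\Gamma)=\min_i\operatorname{ord}_\Gamma x_i,\qquad h(\Gamma)=\operatorname{ord}_\Gamma H\ge0 .$$
Both vanish on the discs, and $r\ge1$ on the compact components.

An edge is *flat* if its endpoints have the same level. Every other edge $e$ is oriented from the smaller level to the larger, say from $\Gamma'$ to $\Gamma$. We attach to it a *weight* and a *flow*,
$$w_e=r(\Gamma)-r(\Gamma')\ge1,\qquad \sigma_e=h(\Gamma)-h(\Gamma').$$
Its *direction* is the value of $[x_1:\dots:x_4]$ at the node.

**Restriction of $x$.** For a compact vertex $\Gamma$, let $\xi_\Gamma$ be the restriction of $x/t^{r(\Gamma)}$ to $\Gamma$. Near a node where $\Gamma=\{u=0\}$ meets $\Gamma'=\{v=0\}$, the vector $x$ is $u^{r(\Gamma)}v^{r(\Gamma')}$ times a nonvanishing holomorphic vector.

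Hence $\xi_\Gamma$ has a pole of order $w_e$ at each incoming edge, and a zero of order $w_e$ at each outgoing edge. It is finite and nonzero elsewhere. At a flat edge, the maps of the two endpoints take the same value. As in (4),
$$\sum_{e\text{ outgoing}}w_e\le\sum_{e\text{ incoming}}w_e. \tag{6}$$
In particular, if $\Gamma$ has no incoming edge, then $\xi_\Gamma$ is constant and $\Gamma$ has no outgoing edge.

**Restriction of $H$.** The restriction of $H/t^{h(\Gamma)}$ to $\Gamma$ has order $h(\Gamma')-h(\Gamma)$ at a node shared with $\Gamma'$. Let $z(\Gamma)\ge0$ be the number of its other zeros, counted with multiplicity. This is also the number of zeros of $H$ on nearby fibres that converge to $\Gamma$. Since a principal divisor has degree zero,
$$z(\Gamma)=\sum_{\text{edges }\Gamma\Gamma'}\big(h(\Gamma)-h(\Gamma')\big). \tag{7}$$

For an integer $\rho\ge1$, let $E_\rho$ be the set of edges going from a level $<\rho$ to a level $\ge\rho$. A zero of $H$ converging to $\Gamma$ has $|x|\asymp|t|^{r(\Gamma)}$. By Lemma 4.5(3), the real zeros can only converge to vertices of level at least $a$. Summing (7) over these vertices gives
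$$k\le\sum_{e\in E_a}\sigma_e. \tag{8}$$

**The first level.** The set $E_1$ has one edge for each branch of $X$. Its weight is the multiplicity of the branch, and its flow is the order of $H(0,\cdot)$ on the branch. The edge of $L_j$ has weight $1$, flow $M$ and direction $y_j$. Since $M>K$, Lemma 4.1 shows that the other flows add up to at most $K$.

### 4.4. Proof of Theorem 4.2

Since $X$ is a reduced complete intersection curve, $\mu$ is the sum of the orders of $H(0,\cdot)$ on its branches. This gives the bounds on $\mu$. It remains to estimate the right-hand side of (8).

For $\rho=1,\dots,a$, we construct a set $I\subset\{1,\dots,2N\}$, a number $\kappa\ge K$, and a *marked* edge $e_j\in E_\rho$ for each $j\in I$. The edge $e_j$ has weight one and direction $y_j$. It therefore ends at a vertex $\Gamma_j$ of level exactly $\rho$. We write $\sigma_j$ for its flow and $h_j=h(\Gamma_j)$.

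Along an oriented edge $e$, interpolate the height as an affine function $h_e$ of the level. Its slope is $\sigma_e/w_e$. Summing over the unmarked edges of $E_\rho$, put
$$\Lambda=\sum\sigma_e,\qquad \Theta=\sum w_e\,h_e(\rho).$$
We maintain the two inequalities
$$\Theta\le\kappa\rho, \tag{9}$$
$$\Lambda+\sum_{j\in I'}\sigma_j\le\kappa+\sum_{j\in I'}\min\Big(M,\frac{h_j}{\rho}\Big)\qquad\text{for every }I'\subset I. \tag{10}$$

At $\rho=1$, mark the edges of all $2N$ lines and take $\kappa=K$. Then $\Theta=\Lambda\le K$ and $\sigma_j=h_j=M$, so (9) and (10) hold. At each level we proceed as follows.

**Step 1: unmarking.** If some $j\in I$ has $h_j\le\kappa\rho$, remove $j$ from $I$ and replace $\kappa$ by $2\kappa$. This adds $h_j$ to $\Theta$, so (9) is preserved. It adds $\sigma_j$ to $\Lambda$, and the new inequality (10) for $I'$ follows from the old one for $I'\cup\{j\}$.

Repeat until
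$$h_j>\kappa\rho\qquad\text{for all }j\in I.$$
Over the whole construction, at most $2N$ indices are removed. Hence we always have $\kappa\le4^NK$.

**Step 2: the marked vertices.** Call a vertex of level $\rho$ *low* if its height is at most $\kappa\rho$, and *high* otherwise. By (9), an unmarked edge ending at level $\rho$ ends at a low vertex. The vertices $\Gamma_j$ are high, so all their incoming edges are marked. Consequently, the distinct vertices among them, with their maps $\xi_{\Gamma_j}$, form a curve with general ends of degree $|I|$.

For the map, divide the identity $F_1=0$ by $t^{4\rho}$. By Lemma 4.5(1), this curve lies in $\{A=0\}$ if $\rho<a$, and in $\{P=0\}$ if $\rho=a$.

For the function, $F_1,F_2,F_3$ vanish identically on the surface, and $F_4$ vanishes along $\Gamma_j$ to order $h_j>7\rho$. Dividing by $t^{7\rho}$, we find that the curve lies in $\{\nabla(A^2)=0\}=\{A=0\}$ if $\rho<a$, and in $\{\nabla P=0\}$ if $\rho=a$.

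If $\rho=a$, then Lemmas 3.4, 3.5 and 4.5(2) give $|I|\le330$. By (8) and (10),
$$k\le\Lambda+\sum_{j\in I}\sigma_j\le4^NK+330\,M,$$
which is the required bound.

If $\rho<a$, Lemma 3.2 shows that the vertices $\Gamma_j$ are distinct and that $\xi_{\Gamma_j}$ is a degree-one parametrisation of $L_j$. Thus $\Gamma_j$ has exactly one outgoing edge, of weight one and direction $y_j$. We mark these edges in $E_{\rho+1}$, keeping $I$ and $\kappa$.

Denote the quantities at level $\rho+1$ by primes, so that $h_j'=h_j+\sigma_j'$. It remains to verify (9) and (10) for them.

**Step 3: comparing the flows.** We claim that
$$\Lambda'+\sum_{j\in I'}\sigma_j'\le\Lambda+\sum_{j\in I'}\sigma_j\qquad\text{for every }I'\subset I. \tag{11}$$

A high vertex other than the $\Gamma_j$ has no incoming edge. Hence it has a constant map and no outgoing edge.

Consider the graph formed by the high vertices and the flat edges between them. Two different vertices $\Gamma_i,\Gamma_j$ cannot lie in the same connected component of this graph. Otherwise, take a shortest path joining two such vertices. Its interior vertices have constant maps, so $x/t^\rho$ takes the same nonzero value at all nodes of the path. This value would belong to $L_i\cap L_j=\{0\}$.

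Now sum (7) over all low vertices, together with the components containing $\Gamma_j$ for $j\in I'$. Flat edges inside this set cancel. A flat edge leaving the set goes from a low vertex to a high one, so it contributes negatively. Since $z\ge0$, the total outgoing flow is at most the total incoming flow. Edges that cross level $\rho$ without ending there are unmarked and occur on both sides of (11). This proves the claim.

**Step 4: the inequalities at the next level.** Applying (6) at each low vertex and using $h\ge0$, we get
$$\sum_{e\in E_{\rho+1}\text{ unmarked}}w_e\,h_e(\rho)\le\Theta .$$
Since $w_eh_e(\rho+1)=w_eh_e(\rho)+\sigma_e$, it follows that $\Theta'\le\Theta+\Lambda'$. Taking $I'=\varnothing$ in (10) and (11) gives $\Lambda'\le\kappa$. Hence $\Theta'\le\kappa(\rho+1)$, which is (9).

For (10), split $I'=I_1\sqcup I_2$, where $I_2$ consists of the indices with $h_j'/(\rho+1)<M$. Put
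$$\beta=\Lambda'+\sum_{j\in I'}\sigma_j'-\kappa-|I_1|\,M.$$
Applying (11) and (10), first to $I'$ and then to $I_1$, gives
$$\rho\beta\le\sum_{j\in I_2}h_j,\qquad \beta\le\sum_{j\in I_2}\sigma_j'.$$
Their sum is $(\rho+1)\beta\le\sum_{j\in I_2}h_j'$, which is (10) at level $\rho+1$. This completes the induction and the proof. ∎

## 5. Discussion

We have shown that from four variables on, the real multiplicity admits no lower bound proportional to the complex one. Several questions remain.

First, inequality (1) holds for $n\le2$ and fails for $n\ge4$, but we do not decide it for $n=3$. Our argument does not apply there, because $S$ would be a curve and would carry no holomorphic $2$-form.

Second, we do not know whether the rate $\mu/\log\mu$ is optimal. The logarithm comes from the doubling in Step 1, which forces $M$ to be exponential in $N$. It would be interesting to know whether $\mu_{\mathbb R}\ge\mu^{1-o(1)}$ in each fixed dimension.

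Finally, condition (2) makes our examples transcendental. Examples with real algebraic coefficients also exist. Indeed, the proof of Lemma 2.1 shows that the condition $\mu_{\mathbb R}<k$ is semialgebraic over $\mathbb Q$ in the coefficients, and so is the condition that $\mu$ has a given value. The Tarski–Seidenberg principle therefore applies. Small explicit examples remain to be found.

## Appendix A. Proofs for the real multiplicity

*Proof of Lemma 2.1.* We use Kergin interpolation [14], as is done for zeros of random fields in [8]. For any $l$ nodes in $U$, repetitions allowed, there is a linear projector from $C^{l-1}(U)$ onto the polynomials of degree less than $l$. Its norm is bounded independently of the nodes. It interpolates all derivatives of order less than $m$ at a node repeated $m$ times.

Let $F_\nu\to F$, each with $k$ distinct zeros in $U$. Let $p_\nu$ be the Kergin interpolant of $F_\nu-F$ at these zeros, each taken twice. Then $p_\nu\to0$, and $F+p_\nu$ vanishes at the same points. For functions, interpolate $f_\nu-f$ instead; the doubled nodes preserve the gradients.

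Thus $0$ lies in the closure of the semialgebraic set of perturbations of degree less than $2k$ that produce at least $k$ zeros (or critical points) in $U$. The Nash curve selection lemma [5, §8.1] provides an analytic arc that starts at $0$ and lies in this set for small $t>0$. ∎

*Proof of Lemma 2.2.* The local algebra is unchanged. A perturbation in the variables $x$ extends trivially to the new variables, so $\mu_{\mathbb R}$ does not decrease.

Conversely, take a sequence of perturbations of the enlarged map or function. By the implicit function theorem, the last equations determine $x'=\psi_\nu(x)$ near the origin, with $\psi_\nu\to0$ in $C^\infty$. For a function, these are the equations $\nabla_{x'}f_\nu=0$. Substituting $\psi_\nu$ gives a sequence tending to $F$ or $f$, with the same number of zeros or critical points near the origin. ∎

## Appendix B. Proof of Lemma 4.1

Since $\mathcal Y$ is invariant under conjugation, $V\otimes\mathbb C$ is the space of all forms of degree $2N$ vanishing on $\mathcal Y$. It contains every product of $2N$ linear forms, the $j$-th of which vanishes at $y_j$. Hence its common zero set is $\bigcup L_j$. Moreover, at each nonzero point of $L_j$, the differentials of its elements span the conormal space of the line.

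The conditions imposed below are all nonempty and Zariski open. They can therefore be met by real forms and by rational changes of coordinates.

*The map.* General $B_1,B_2$ meet transversally on $S$. This holds at $\mathcal Y$ by the preceding remark, and elsewhere by Bertini's theorem. Thus $X$ is a reduced union of $16N^2$ lines. A general $H_0=B_3$ vanishes on none of them except the $L_j$. The sum of its orders on the other lines is at most $32N^3\le K$.

*The function.* Put $f_0=A^2+Q$. By Bertini's theorem, $\{f_0=0\}$ is singular exactly along $\bigcup L_j$. A polynomial has finitely many critical values, so these lines form the whole critical set of $f_0$ near the origin.

For general $Q$, the Hessian of $f_0$ has rank three at a general point of $L_j$, with kernel $L_j$. Since $x_4$ does not vanish identically on $L_j$, the Hessian in $x_1,x_2,x_3$ is invertible there. Thus $X$ is smooth of dimension one at these points.

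Away from the critical set, $X$ is the fibre of $[\nabla f_0]$ over $[0:0:0:1]$. In general coordinates this is a general fibre, so it is empty or smooth of dimension one. Hence, near the origin, $X$ is a generically reduced complete intersection curve, and therefore reduced.

Finally, $H_0=\partial_4f_0$ vanishes identically on a branch of $X$ only if that branch is critical, that is, only on the lines $L_j$. The four partial derivatives have degree less than $4N$. By Bézout's inequality [13], the orders of $H_0$ on the remaining branches add up to at most $(4N)^4=K$. ∎
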